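# The kernels of the X-ray and maximal flat Radon transforms on compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the symmetric spaces of compact type that are rigid in the sense of Guillemin, which settles a problem of Gasqui and Goldschmidt. They are the irreducible adjoint spaces whose restricted root system is not $A_r$, $r\ge2$. We also prove that the spheres are the only irreducible spaces on which the X-ray transform of 2-tensors fails to be injective modulo potential tensors. Finally, we classify the spaces on which this injectivity holds in every order. One ingredient is a unique continuation principle for the Saint-Venant operator on maximal flats.

## 1. Introduction

Let $X$ be a Riemannian globally symmetric space of compact type. An *$m$-tensor* is a smooth symmetric covariant tensor field of order $m\ge1$. It is *potential* if it equals $Du$, where $D$ is the symmetrized covariant derivative. The potential 2-tensors are the Lie derivatives of the metric.

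A potential tensor $f$ satisfies two integral conditions.

* **Zero energy:** $\int_\gamma f(\dot\gamma,\dots,\dot\gamma)=0$ for every closed geodesic $\gamma$.
* **The Guillemin condition:** $\int_T f(\xi,\dots,\xi)=0$ for every maximal flat totally geodesic torus $T$ and every parallel vector field $\xi$ on $T$.

The space is *infinitesimally rigid* if all zero-energy 2-tensors are potential. It is *rigid in the sense of Guillemin* if all 2-tensors satisfying the Guillemin condition are potential.

Guillemin [Gu] proved that the first variation of an isospectral deformation of $X$ satisfies the Guillemin condition. This led Gasqui and Goldschmidt to the problem of determining all rigid spaces [Go, GG1].

### Previous results

* For functions, the X-ray transform is treated in [KTV]. Grinberg and Jackson [GJ] proved that the maximal flat transform of functions is injective exactly when $X$ is *adjoint*, that is, when it properly covers no other globally symmetric space.
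* The projective spaces other than spheres are infinitesimally rigid (Michel [Mi], Tsukamoto [Ts]).
* Gasqui and Goldschmidt [GG1] proved infinitesimal rigidity for the complex quadrics of dimension at least three and for Grassmannians. They proved Guillemin rigidity for the real, complex and quaternionic Grassmannians that are adjoint, and obtained corresponding results for 1-forms.
* Using an invariant cubic form, they also constructed irreducible adjoint spaces that are not Guillemin rigid [GG2, GG3].
* In arbitrary order, zero-energy tensors are known to be potential on $\mathbb{RP}^n$ (see Bailey–Eastwood [BE]) and on $\mathbb{CP}^n$ (Eastwood–Goldschmidt [EG]), for $n\ge2$. I know of no such result for any other irreducible space of compact type.

### New results

By a *factor* of $X$ we mean a direct Riemannian factor, possibly $X$ itself.

**Theorem A.** *$X$ is rigid in the sense of Guillemin if and only if it is irreducible and adjoint and its restricted root system is not $A_r$ with $r\ge2$.*

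*Every 1-form satisfying the Guillemin condition is exact if and only if $X$ is irreducible and adjoint.*

The excluded irreducible adjoint spaces are those covered by $SU(n)/SO(n)$, $SU(n)$ or $SU(2n)/Sp(n)$ with $n\ge3$, or by $E_6/F_4$. By Guillemin's theorem, on every other irreducible adjoint space the first variation of any isospectral deformation is a Lie derivative of the metric. Examples are the groups $SO(2n+1)$, $G_2$, $F_4$ and $E_8$.

**Theorem B.** *Let $m\in\{1,2\}$. Every zero-energy $m$-tensor on $X$ is potential if and only if no factor of $X$ is a sphere.*

Call a space *of type C* if it is irreducible and simply connected, with restricted root system $C_r$, $r\ge1$. Here $C_1=A_1$ and $C_2=B_2$. These spaces are the spheres, the irreducible Hermitian spaces of tube type, the groups $Sp(r)$, and $Sp(2r)/Sp(r)\times Sp(r)$.

**Theorem C.** *If $X$ has no factor of type C, then zero-energy tensors of every order are potential. If $X$ has such a factor, there are non-potential zero-energy tensors of every sufficiently large order.*

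In particular, injectivity modulo potential tensors holds in all orders on $\mathbb{HP}^n$ ($n\ge2$), on $\mathbb{OP}^2$, on $SU(n)$ ($n\ge3$), and on every adjoint space.

The new assertions are the sufficiency statements, beyond the cases listed above, and the counterexamples of type C in rank at least two. The other counterexamples follow known constructions and are included for completeness.

### Method

We follow Agrawal, Krishnan and Sahoo [AKS] in considering the Saint-Venant operator. They pass from a tensor to its Saint-Venant tensor, which removes the gauge and has scalar components, and then propagate the vanishing of that tensor by unique continuation.

We work with its Fourier components on the maximal flats, where an induction on frequency loosely resembles their continuation. The Guillemin condition gives vanishing at frequency zero, and Section 3 propagates it through the weight lattice. In Euclidean space, vanishing of the Saint-Venant tensor yields a potential. Sections 4 and 5 prove the required analogue on $X$, using invariant theory from [KR] and an argument on multiplicities that goes back to Borho and Kraft [BK].

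## 2. Preliminaries

### 2.1. Structure theory

For the following facts see [H1, Ch. VII, §§8–9] and [KR].

Write $X=U/U_0$, with $U$ compact, semisimple and simply connected. Let $G,K$ be the complexifications of $U,U_0$. Let $\theta$ be the involution and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ its eigenspace decomposition. Let $\mathfrak a\subset\mathfrak p$ be the complexification of a maximal abelian subspace $\mathfrak a_0$ of the real tangent space $\mathfrak p_0$. Put $r=\dim\mathfrak a$, $A=\exp\mathfrak a$, and
$$L=Z_G(\mathfrak a)=(L\cap K)A.$$

Let $\Sigma$ be the restricted root system, $\Phi$ its set of indivisible roots, $Q$ the root lattice and $W$ the Weyl group. We identify characters of $A$ with their differentials.

Put $K^0=G^\theta$, $A^+=\{a\in A:\alpha(a)^2=1\text{ for all }\alpha\in\Phi\}$ and $K^+=K^0A^+$. Then:

* $K^0\subset K\subset K^+$, and $K^+/K^0$ is a finite abelian group.
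* $X$ is simply connected exactly when $K=K^0$, and adjoint exactly when $K=K^+$.
* $K^+$ is the preimage of the fixed group of $\theta$ in the adjoint group of $G$.
* $A\cap K^0$ is generated by the elements $\exp(\pi i\beta^\vee)$, $\beta\in\Sigma$.
* The characters of $A$ that are trivial on $A^+$ form the lattice $2Q$.

Let $I=\mathbb C[\mathfrak p]^K\cong\mathbb C[\mathfrak a]^W$, and let $\pi:\mathfrak p\to\mathfrak c=\operatorname{Spec}I$ be the quotient map. An element $\xi\in\mathfrak p$ is *regular* if its centralizer satisfies $\dim\mathfrak g_\xi=\dim L$, or equivalently $\dim\mathfrak p_\xi=r$. We use the following results of Kostant and Rallis [KR].

**(KR1)** $\mathbb C[\mathfrak p]$ is free over the polynomial ring $I$, and the fibres of $\pi$ are reduced.

**(KR2)** The regular elements of each fibre form one dense $K^+$-orbit. The non-regular set has codimension at least two in $\mathfrak p$.

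**(KR3)** There is an affine subspace $Y\subset\mathfrak p$ of regular elements that $\pi$ maps isomorphically onto $\mathfrak c$.

Let $\Delta\in I$ be a squarefree equation for the image of the root hyperplanes. The regular semisimple set is
$$\mathfrak p_{rs}=\{\Delta\ne0\}\cong K\times_{N_K(\mathfrak a)}\mathfrak a_{reg}.$$

For each $\alpha\in\Phi$ choose a $\theta$-stable subalgebra $\mathfrak s_\alpha\cong\mathfrak{sl}_2$, spanned by $\alpha^\vee$ and root vectors for $\pm\alpha$. It has a standard basis $e_+,h,e_-$ with $h\in\mathfrak k$, $e_\pm\in\mathfrak p$ and $\alpha^\vee=e_++e_-$. Set
$$\mathfrak b_\alpha=\{z+\eta:\ z\in\ker\alpha,\ \eta=xe_++ye_-\}\subset\mathfrak p .$$
Then $\mathfrak a=\{x=y\}$, and $\exp(\mathbb Ch)\,\mathfrak a$ is dense in $\mathfrak b_\alpha$.

### 2.2. Tensors as equivariant polynomials

We may work with complex tensors. An $m$-tensor is a function $f(g,\xi)$ on $U\times\mathfrak p_0$ that is a homogeneous polynomial of degree $m$ in $\xi$ and satisfies $f(gk,\xi)=f(g,k\xi)$. In these terms
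$$Df(g,\xi)=\tfrac{d}{dt}f(g\exp t\xi,\xi)\big|_{t=0}.$$

For a finite-dimensional $G$-module $V$, let $E=E(V)$ be the space of $K$-equivariant polynomial maps $\mathfrak p\to V$. By (KR1) it is a graded free $I$-module of finite rank. Its fibre $E(c)$ at $c\in\mathfrak c$ is the space of equivariant regular maps $\pi^{-1}(c)\to V$. Define an $I$-linear operator on $E$ by
$$(DF)(\xi)=\xi\cdot F(\xi).$$
For a tensor $f$ and $v\in V$, put $f_v(\xi)=\int_Uf(g,\xi)\,g^{-1}v\,dg$. Then $f_v\in E$ and $(Df)_v=D(f_v)$.

For $F\in E$ write $F|_{\mathfrak a}=\sum_\lambda F_\lambda$, where $F_\lambda$ takes values in the weight space $V_\lambda$. We call $\lambda$ a *weight of $F$* if $F_\lambda\ne0$. By equivariance, every weight of $F$ is trivial on $A\cap K$. Define the **Saint-Venant coefficients** by
$$S_\lambda F=F_\lambda|_{\ker\lambda}.$$
In particular $S_0F=F_0$.

These are the Fourier components of the Saint-Venant tensor on a flat. Indeed, apply the operator $R$ of [AKS] to a Fourier mode $e^\lambda p(\xi)$ and contract each skew pair of indices with $(\xi,\xi')$. The result is
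$$2^{-m}e^\lambda\, p\big(\lambda(\xi')\xi-\lambda(\xi)\xi'\big).$$
For $\lambda\neq0$ this carries exactly the information in $p|_{\ker\lambda}$.

**Lemma 2.1.**

1. *If $f$ satisfies the Guillemin condition, then $S_0f_v=0$. If $f$ has zero energy, then $S_\lambda f_v=0$ for all $\lambda$.*
2. *If $f_v\in DE(V)$ for all irreducible $V$ and all $v\in V$, then $f$ is potential.*
3. *Suppose $F\in E\setminus DE$ is homogeneous of degree $m$ and all $S_\lambda F$ vanish. Then $X$ has a non-potential zero-energy $m$-tensor.*

*Proof.* (1) Under the Guillemin condition, the average of $a f_v(\xi)$ over $a\in\exp\mathfrak a_0$ vanishes for $\xi\in\mathfrak a_0$. This average is $(f_v)_0(\xi)$.

If $f$ has zero energy, then $\int_0^1\exp(t\xi)f_v(\xi)\,dt=0$ for all $\xi\in\mathfrak a_0$ with $\exp\xi=1$. Thus $(f_v)_\lambda$ vanishes at the lattice points of $\ker\lambda$, and these are Zariski dense in $\ker\lambda$.

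(2) Let $v_i,\ell_i$ be dual bases. The Peter–Weyl component of $f$ associated with $V$ is $\dim V\sum_i\ell_i(gf_{v_i}(\xi))$, so it is potential. Since $D$ has injective symbol, $f=f^s+Du$ with $f^s,u$ smooth and $D^*f^s=0$. Every component of $f$ is orthogonal to $f^s$. Hence $f^s=0$.

(3) The tensors $\ell_i(gF(\xi))$ have zero energy. Indeed, a closed geodesic has the form $g\exp(t\xi)U_0$, $0\le t\le1$, with $\xi\in\mathfrak a_0$ and $\exp\xi\in K$. The integral over it is $\sum_{\lambda(\xi)=0}\ell_i(gF_\lambda(\xi))=0$. If each of these tensors were of the form $Du_i$, we would have $F=D\sum_i(u_i)_{v_i}$. ∎

Suppose all $S_\lambda F$ vanish. Then
$$u_F=\sum_{\lambda\ne0}F_\lambda/\lambda$$
is an $N_K(\mathfrak a)$-equivariant polynomial on $\mathfrak a$. It extends equivariantly to a regular map on $\mathfrak p_{rs}$, and
$$\xi\cdot u_F(\xi)=F(\xi),\qquad \Delta^ku_F\in E\ \text{ for some }k. \tag{1}$$

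### 2.3. Generic points of the walls

Call $z\in\ker\alpha$ *generic* if every root and every weight of $V$ that vanishes at $z$ is a multiple of $\alpha$. As $\alpha$ and the generic point $z$ vary, the points $\pi(z)$ are dense in $\{\Delta=0\}\subset\mathfrak c$.

For generic $z$, the eigenvalues of $\alpha^\vee$ on $\mathfrak g_z$ are even, and its kernel there is $\mathfrak l$. So $\dim(\mathfrak g_z)_{e_\pm}=\dim L$, and the elements $z+e_\pm$ are regular. Each element of $A^+$ either fixes or interchanges $e_+$ and $e_-$. By (KR2),
$$K(z+e_+)\cup K(z+e_-)\ \text{ is dense in }\ \pi^{-1}(\pi(z)). \tag{2}$$

## 3. Unique continuation for the Saint-Venant coefficients

**Lemma 3.1.** *Let $F\in E$ and $\alpha\in\Phi$. Let $\lambda=\mu+n\alpha$, where $\mu(\alpha^\vee)=0$ and $n\ge2$ is an integer. Suppose that*
$$S_{\mu+k\alpha}F=0\qquad\text{for }k=-n+2,\,-n+4,\dots,\,n-2 .$$
*If $\mu\ne0$, then $S_\lambda F$ is divisible by $(\alpha|_{\ker\lambda})^{n-1}$. If $\mu=0$ and $n$ is even, then $S_\lambda F=0$.*

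*Proof.* Decompose $V$ into irreducible modules for $\ker\alpha\oplus\mathfrak s_\alpha$. It suffices to treat the component $F'$ of $F|_{\mathfrak b_\alpha}$ in a summand containing the weight $\lambda$. On this summand $\ker\alpha$ acts by $\mu$. Its dimension is $2j+1$ for an integer $j\ge n$. Let $v$ span the kernel of $h$ in it.

Since $F'$ is $h$-equivariant, it is a combination, with coefficients polynomial in $z$ and $xy$, of the maps
$$w_k=x^ke_+^kv,\qquad w_{-k}=y^ke_-^kv\qquad(k\ge0).$$
We have $\eta\, w_0=w_1+w_{-1}$. For $k\ge1$, the map $\eta\, w_{\pm k}$ equals $w_{\pm(k+1)}$ plus a constant multiple of $xy\,w_{\pm(k-1)}$. By induction there are scalar polynomials $p_0,p_1$ with
$$F'=p_0(z,xy,\eta)\,v+p_1(z,xy,\eta)\,(xe_+-ye_-)v, \tag{3}$$
where $\eta$ acts as an operator.

Realize the summand as binary forms of degree $2j$ in variables $s_1,s_2$, with $\alpha^\vee$ diagonal and $h$ generating the rotations. Up to nonzero constants,
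$$v=(s_1^2+s_2^2)^j,\qquad (e_+-e_-)v=s_1s_2(s_1^2+s_2^2)^{j-1}.$$
The monomial $s_1^{j+k}s_2^{j-k}$, $|k|\le j$, has weight $\mu+k\alpha$. It occurs in the first form exactly when $k\equiv j\pmod2$. It occurs in the second exactly when $k\not\equiv j\pmod 2$.

Now restrict (3) to $\xi=z+t\alpha^\vee\in\mathfrak a$. For $|k|\le j$ and $k\equiv n\pmod 2$ we obtain
$$F'_{\mu+k\alpha}(\xi)=p\big(z,t,k\alpha(\xi)\big)\,b_k .$$
Here the vectors $b_k$ are nonzero and the scalar polynomial $p$ does not depend on $k$. On $\ker(\mu+k\alpha)$ we have $k\alpha(\xi)=-\mu(z)$. Therefore
$$S_{\mu+k\alpha}F'=q|_{\ker(\mu+k\alpha)}\,b_k,\qquad q(\xi)=p(z,t,-\mu(z)).$$
Thus one scalar polynomial $q$ controls the whole string.

If $\mu=0$ and $n$ is even, the hypothesis for $k=0$ gives $q=0$. If $\mu\ne0$, then $q$ is divisible by the $n-1$ pairwise non-proportional forms $\mu+k\alpha$ in the hypothesis. On $\ker\lambda$ these restrict to $(k-n)\alpha$. ∎

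**Lemma 3.2.** *Let $\Phi$ be irreducible, and suppose $\nu\in Q$ is not a multiple of a root. Let $\delta$ be the degree of the least common multiple of the polynomials*
$$(\alpha|_{\ker\nu})^{\nu(\alpha^\vee)-1},\qquad\alpha\in\Phi,\quad\nu(\alpha^\vee)\ge2 .$$
*Then $\delta\ge2$. If $\Phi$ is not of type $A$, then $\delta\ge3$.*

*Proof.* We may assume that $\nu(\alpha^\vee)\le3$ for all $\alpha$, since otherwise $\delta\geq 3$.

In type $B_r$, $r\ge2$, we have $Q=\mathbb Z^r$, and the short roots $\varepsilon_i$ have coroots $2\varepsilon_i$. So the coordinates of $\nu$ lie in $\{0,\pm1\}$. At least three are nonzero, since $\nu$ is neither zero nor a root. The corresponding short roots have pairwise non-proportional restrictions to $\ker\nu$. Hence $\delta\ge3$.

In all other types the short roots form an irreducible simply laced system $\Psi$ that generates $Q$. If $\Phi$ is simply laced, then $\Psi=\Phi$. For $C_r$ ($r\ge3$), $F_4$ and $G_2$, the system $\Psi$ is $D_r$, $D_4$ and $A_2$ respectively. Normalize so that $(\beta,\beta)=2$ on $\Psi$.

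Write $\nu=\beta_1+\dots+\beta_k$ with $\beta_i\in\Psi$ and $k$ minimal. Then $k\ge2$, and all $(\beta_i,\beta_j)\ge0$ by minimality. Since
$$2\le(\nu,\beta_i)=2+\sum_{j\ne i}(\beta_i,\beta_j)\le3,$$
the Gram matrix is a direct sum of blocks $(2)$ and $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$. So the $\beta_i$ are linearly independent. If $k\ge3$, their restrictions to $\ker\nu$ are pairwise non-proportional, and $\delta\ge3$. Two cases remain.

*Case $k=2$, $(\beta_1,\beta_2)=1$.* Here $(\nu,\beta_1)=3$, so $\delta\ge2$. In type $G_2$ the vector $\nu$ would be a long root, which is excluded.

Suppose the rank is at least three. By irreducibility, some $\gamma\in\Psi$ is neither in the plane of $\beta_1,\beta_2$ nor orthogonal to it. Its projection is one of the six minuscule weights of the $A_2$ system in that plane. These are permuted transitively by $\pm W(A_2)$, and $\nu/3$ is one of them. We can therefore arrange that $(\nu,\gamma)=2$. This gives $\delta\ge3$.

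*Case $k=2$, $(\beta_1,\beta_2)=0$.* In any decomposition $\nu=\gamma+\gamma'$ with $\gamma,\gamma'\in\Psi$, we have $(\nu,\gamma)=2$, and $\gamma-\nu/2$ is a unit vector orthogonal to $\nu$. So different unordered decompositions give non-proportional restrictions.

In $A_r$ there are two such decompositions. In $D_r$, $r\ge4$, the vector $\nu$ is $2\varepsilon_1$ or $\varepsilon_1+\dots+\varepsilon_4$ up to signs and permutations, and there are at least three. In $E_6,E_7,E_8$ the roots orthogonal to a given root form an irreducible system ($A_5,D_6,E_7$). So all orthogonal pairs of roots are conjugate, and each lies in a $D_4$ subsystem.

Finally, if $\Phi=C_3$, so that $\Psi=A_3$, then $\nu$ would be a long root, which is excluded. ∎

**Proposition 3.3.** *Let $X$ be irreducible and adjoint, and let $F\in E$ be homogeneous of degree $m$. Assume either that $m=1$, or that $m=2$ and $\Phi$ is not $A_r$ with $r\ge2$. If $S_0F=0$, then $S_\lambda F=0$ for all $\lambda$.*

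*Proof.* Suppose not, and choose $\lambda$ of minimal length with $S_\lambda F\ne0$. Since $K=K^+$, we have $\lambda=2\nu$ with $0\ne\nu\in Q$. By minimality, Lemma 3.1 applies to every $\alpha\in\Phi$ with $n=\nu(\alpha^\vee)\ge2$.

If $\nu$ is a multiple of a root, then $\nu=k\alpha$ with $\alpha\in\Phi$ and $k$ a positive integer. So $\mu=0$ and $n=2k$, and Lemma 3.1 gives $S_\lambda F=0$. In rank one this is the only case.

Otherwise Lemmas 3.1 and 3.2 show that $S_\lambda F$ is divisible by a polynomial of degree greater than $m$. Again $S_\lambda F=0$, a contradiction. ∎

## 4. Constructing the potential on adjoint spaces

**Proposition 4.1.** *Suppose $K=K^+$. If $F\in E$ and all $S_\lambda F$ vanish, then $F\in DE$.*

We will remove the poles in (1) by changing the solution by elements of $\ker D$. The first lemma is a form of the multiplicity theorem for induced orbits in [BK]. We include a proof.

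**Lemma 4.2.** *Let $H$ be a connected reductive group and $P=LN$ a parabolic subgroup with Levi factor $L$. Let $\mathfrak z$ be the centre of $\mathfrak l$. Let $V$ be a finite-dimensional $H$-module and $d=\dim V^L$. Suppose $e\in\mathfrak n$ satisfies $\dim H_e=\dim L$. Then:*

1. *There are $P$-equivariant polynomial maps $\psi_1,\dots,\psi_d:\mathfrak z\oplus\mathfrak n\to V$ that are linearly independent at $e$.*
2. *$\dim V^{H_e}\le d$.*

*Proof.* Counting dimensions shows that $Pe$ is dense in $\mathfrak n$. So evaluation at $e$ is injective on $B=(\mathbb C[\mathfrak n]\otimes V)^P$.

For generic $t\in\mathfrak z$ we have $t+\mathfrak n\cong P/L$. The equivariant polynomial maps $t+\mathfrak n\to V$ therefore form a space of dimension $d$. Taking leading terms gives $\dim B\ge d$.

The variety $H\times_P\mathfrak n=T^*(H/P)$ has trivial canonical bundle. It is proper and generically finite over the affine variety $\overline{He}$. By the Grauert–Riemenschneider theorem [GR], its structure sheaf has no higher cohomology. Consequently
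$$H^1(P,\mathbb C[\mathfrak n]\otimes V)=\big(H^1(T^*(H/P),\mathcal O)\otimes V\big)^H=0 .$$

Filter $\mathbb C[\mathfrak z\oplus\mathfrak n]$ by the powers of the ideal of $\mathfrak n$. The filtration is finite in each degree. Its quotients are sums of copies of $\mathbb C[\mathfrak n]$, because $P$ acts trivially on $(\mathfrak z\oplus\mathfrak n)/\mathfrak n$. So every element of $B$ extends to an equivariant polynomial on $\mathfrak z\oplus\mathfrak n$.

Extensions of independent elements of $B$ are independent at $e$, and hence at a generic point. Such a point is $P$-conjugate to a point of $\mathfrak z$, where all values lie in $V^L$. Thus $\dim B=d$, which proves (1).

A vector $v\in V^{H_e}$ defines an equivariant map $He\to V$. The boundary of a nilpotent orbit has codimension at least two, so this map extends to the normalization of $\overline{He}$. Pulling back to the smooth variety $H\times_P\mathfrak n$ gives an element of $B$ with value $v$ at $e$. This proves (2). ∎

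For the rest of this section $K=K^+$. This group contains the centre of $G$, so elements of $E$ take values in the vectors fixed by the centre. We may therefore replace $G$ by its adjoint group, with $K=G^\theta$. The character lattice of $A$ is then $Q$. Put $d=\dim V^L$.

**Lemma 4.3.** *There is a decomposition $E=E_0\oplus E_1$ into free $I$-modules, with $E_0$ of rank $d$ and $DE_0=0$.*

*Proof.* Let $e$ be the nilpotent point of $Y$, and let $Y_{rs}=Y\cap\mathfrak p_{rs}$. We first show that the morphism
$$Y_{rs}\to\mathrm{Gr}_d(V),\qquad s\mapsto V^{G_s},$$
extends regularly to a neighbourhood of $e$.

Choose a parabolic subgroup $P=LN$ of $G$. The map $G\times_P(\mathfrak z\oplus\mathfrak n)\to\mathfrak g$ is proper. If $[g,e']$ lies over $e$, then $e'\in\mathfrak n$ and $\dim G_{e'}=\dim L$. So $e'$ lies in the dense $P$-orbit of $\mathfrak n$, and $\dim P_{e'}=\dim L$. The fibre over $e$ is therefore the finite set $G_{e'}/P_{e'}$.

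Let $s_i\to e$ with $s_i\in Y_{rs}$, and write $s_i=g_it_i$ with $t_i\in\mathfrak a_{reg}$. A subsequence of $[g_i,t_i]$ converges to a point $[g,e']$ of this finite fibre. Take the maps $\psi_j$ given by Lemma 4.2 for $e'$. The assignment
$$[g'',w]\mapsto g''\operatorname{span}\{\psi_j(w)\}$$
is a continuous map to $\mathrm{Gr}_d(V)$ near $[g,e']$. Its value at $[g_i,t_i]$ is $g_iV^L=V^{G_{s_i}}$. Hence $V^{G_s}$ has only finitely many limit values as $s\to e$.

The closure of the graph of our morphism is thus proper and birational over the smooth variety $Y$, with finite fibre over $e$. Zariski's main theorem gives the extension.

Choose a local frame near $e$ and clear denominators. We obtain polynomial maps $\varphi_1,\dots,\varphi_d:Y\to V$ that are independent at $e$ and satisfy $\varphi_j(s)\in V^{G_s}$ on $Y_{rs}$.

The formula $\varphi_j(ks)=k\varphi_j(s)$ defines equivariant regular maps on $\mathfrak p_{rs}$. By (KR2) and (KR3), the action map from $K\times Y$ to the regular set is a surjective submersion. So these maps are locally bounded near every regular point, and they extend to the regular set. By the codimension statement in (KR2), they extend to $\mathfrak p$. They satisfy $D\varphi_j=0$, because $s\in\mathfrak g_s$.

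Evaluation at $e$ shows that the $\varphi_j$ have independent images in $E(\pi(0))$. Since $\ker D$ is graded, it contains $d$ homogeneous elements with independent images there. By the graded Nakayama lemma, they are part of a basis of $E$. ∎

**Lemma 4.4.** *For generic $z\in\ker\alpha$, the kernel of $D$ on $E(\pi(z))$ has dimension at most $d$.*

*Proof.* Put $\xi=z+e_+$. By (KR2), an element of this kernel is determined by its value $v$ at $\xi$. The vector $v$ is fixed by $K_\xi$, and $\xi v=0$. We claim that it is fixed by $G_\xi$.

The Jordan decomposition gives $zv=e_+v=0$. Since $z$ is generic, $\ker\alpha$ kills $v$. Since $\xi$ is regular, $\mathfrak p_\xi=\ker\alpha\oplus\mathbb Ce_+$. Hence $\mathfrak g_\xi=\mathfrak k_\xi\oplus\mathfrak p_\xi$ kills $v$.

The group $G_z$ is connected and reductive, and it centralizes $\ker\alpha$. The group $G_\xi=(G_z)_{e_+}$ is generated by its identity component and the centralizer $C$ of $\mathfrak s_\alpha$ in $G_z$ [CM, §3.7]. The group $C$ is $\theta$-stable and lies in $L$.

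Write $c\in C$ as $c=ka$, with $k\in K\cap L$ and $a\in A$. Then $a^2=\theta(c)^{-1}c\in C$, so $\alpha(a^2)=1$. Since $\alpha$ is primitive in $Q$, its kernel in $A$ is the connected group $\exp(\ker\alpha)$. Choose $b$ in that group with $b^2=a^2$. Then $ab^{-1}$ has square one, so it is fixed by $\theta$. Thus $cb^{-1}\in K_\xi$, while $b$ lies in the identity component of $G_\xi$. So $cv=v$, which proves the claim.

Now apply Lemma 4.2(2) to $H=G_z$, the element $e_+$, and the parabolic subgroup defined by $h$. Its Levi factor is conjugate to $L$, since $h$ is conjugate to $\alpha^\vee$. We obtain $\dim V^{G_\xi}\le d$. ∎

*Proof of Proposition 4.1.* By (1) and Lemma 4.3, $\Delta^kF=Dw$ for some $w\in E_1$. Choose $k\ge0$ minimal, and suppose $k>0$.

Let $c=\pi(z)$, with $z$ a generic point of a wall. Then $Dw$ vanishes in $E(c)$. By Lemmas 4.3 and 4.4, the kernel of $D$ on $E(c)$ is $E_0(c)$. Since $w\in E_1$, its image in $E(c)$ is zero.

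These points $c$ are dense in $\{\Delta=0\}$. So $\Delta$ divides every coordinate of $w$ in a basis of $E_1$. This contradicts the minimality of $k$. ∎

## 5. Constructing the potential in general

Now let $K$ be arbitrary, with $G$ again simply connected.

**Proposition 5.1.** *Let $F\in E$ be homogeneous of degree $m$, with all $S_\lambda F=0$. Suppose either that $X$ has no factor of type C, or that $m\le2$ and no factor of $X$ is a sphere. Then $F\in DE$.*

The average of $F$ over $K^+/K$ restricts to $\sum_{\lambda\in2Q}F_\lambda$ on $\mathfrak a$. It lies in $DE$ by Proposition 4.1. After subtracting it, we may assume:
$$\text{all }S_\lambda F\text{ vanish, and }F\text{ has no weight in }2Q. \tag{4}$$
Under (4), $F\in DE$ if and only if $u=u_F$ is polynomial. Indeed, a polynomial solution minus its $K^+$-average agrees with $u$ on $\mathfrak a$, and hence everywhere.

For $\alpha\in\Phi$, let $u^\alpha$ be the component of $u|_{\mathfrak b_\alpha}$ in $V^\alpha=\bigoplus_{\lambda\in\mathbb C\alpha}V_\lambda$.

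**Lemma 5.2.** *Assume (4).*

1. *If $u^\alpha$ is polynomial, so is $u|_{\mathfrak b_\alpha}$.*
2. *If $u|_{\mathfrak b_\alpha}$ is polynomial for every $\alpha\in\Phi$, so is $u$.*
3. *$u^\alpha=0$ unless $\alpha$ is a long root of a factor of type C. In $C_1$, both roots count as long.*

*Proof.* (1) The map $u|_{\mathfrak b_\alpha}$ is $\exp(\mathbb Ch)$-equivariant and polynomial on $\mathfrak a$. So it can have poles only along $x=0$ and $y=0$.

On the sum of the weight spaces outside $V^\alpha$, the operators $z+e_\pm$ are invertible for generic $z$. By (1), the component of $u$ in that sum has no pole along either hyperplane.

(2) Suppose $w=\Delta^ku\in E$ with $k>0$. Then $w(z+e_\pm)=0$ for every $\alpha$ and every generic $z$. By (2) and the freeness of $E$, we get $w\in\Delta E$. Thus $k$ can be lowered to zero.

(3) If $u^\alpha\ne0$, it is nonzero on $\mathfrak a$. So $F$ has a weight $\lambda=n\alpha\notin2Q$. This weight is trivial on $A\cap K$, so $\lambda(\beta^\vee)$ is even for all $\beta\in\Sigma$. Taking $\beta=\alpha$ shows that $n$ is an integer, which must be odd. Since $2\alpha$ is trivial on $A^+$, the root $\alpha$ is itself trivial on $A\cap K$.

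In particular $\alpha(\beta^\vee)$ is even for every $\beta\in\Sigma$. The only indivisible roots with this property are the long roots of components $C_r$, $r\ge1$.

Let $G=G_1\times G'$ be the decomposition defined by this component. In type $C_r$ the group $A_1^+/(A_1\cap K_1^0)$ has order two, and $\alpha$ is its nontrivial character. Since $K=K^0(A\cap K)$, it follows that $K=K_1^0\times K'$ for some $K'\subset G'$. So the simply connected space of this component is a factor of $X$. ∎

This proves Proposition 5.1 when there is no factor of type C. The remaining case reduces to the three-dimensional complex quadric. Its rigidity is due to Gasqui and Goldschmidt [GG1]. We give a short direct proof.

**Lemma 5.3.** *Let $(\mathfrak g,\mathfrak k)=(\mathfrak{so}_5,\mathfrak{so}_2\oplus\mathfrak{so}_3)$ and $K=K^0$. If $F$ satisfies (4) and is homogeneous of degree $m\in\{1,2\}$, then $u$ is polynomial.*

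*Proof.* Here $\mathfrak p_0=\mathbb R^2\otimes\mathbb R^3$. Put $a_t=(\cos t,\sin t)$. The maximal abelian subspaces are spanned by $a_t\otimes b$ and $a_{t+\pi/2}\otimes b'$, where $b\perp b'$.

By Lemma 5.2 for the short roots, $u$ is a homogeneous polynomial of degree $m-1$ on every subspace
$$\mathbb R(a_t\otimes b)\oplus(a_{t+\pi/2}\otimes b^\perp),\qquad b\neq0 .$$
This subspace contains all maximal abelian subspaces through $a_t\otimes b$. So $u(a_t\otimes b)$ is well defined as a limit along any of them. As a function of $b$, it is constant (if $m=1$) or linear (if $m=2$) on every plane in $\mathbb R^3$. It is therefore constant or linear on $\mathbb R^3$. By equivariance, it is a trigonometric polynomial in $t$.

For $\xi=a_t\otimes b+a_{t+\pi/2}\otimes b'$ with $b\perp b'$, put
$$\zeta_\pm=e^{\pm it}(b\pm ib'),\qquad \tau=\frac{\zeta_+\cdot\zeta_+}{\zeta_-\cdot\zeta_-}=e^{4it}.$$
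The $\zeta_\pm\in\mathbb C^3$ are linear coordinates on $\mathfrak p$.

If $m=1$, then $u(\xi)$ depends only on $t$ and has period $\pi/2$. If $m=2$, then $u(a_t\otimes b)=\sum_{n\text{ odd}}e^{int}B_nb$ for linear maps $B_n$, and so
$$u(\xi)=\sum_{n\text{ odd}}e^{int}B_n(b+i^nb')=\sum_k\tau^k(B_{4k+1}\zeta_++B_{4k-1}\zeta_-).$$
In both cases $u=\sum_k\tau^k\ell_k$, with unique homogeneous polynomials $\ell_k$ of degree $m-1$. The function $\tau$ is a semi-invariant of $K$. By uniqueness, each term $\tau^k\ell_k$ is equivariant.

Suppose the largest $k$ with $\ell_k\ne0$ is positive. Since $\xi\cdot u(\xi)$ is polynomial,
$$\xi\cdot\ell_k(\xi)=0\quad\text{on the quadric }\zeta_-\cdot\zeta_-=0. \tag{5}$$

Take the triple $e_+,h,e_-$ of a long root. Label it so that $e_\pm$ is a null vector in the $\zeta_\pm$-space. Then $h$ has eigenvalues $2,1,0$ on the $\zeta_+$-space and the opposite eigenvalues on the $\zeta_-$-space. Thus $\tau(\exp(sh)\xi)=e^{4s}\tau(\xi)$. It follows that $\ell_k(e_\pm)$ has $h$-weight $4k\pm2(m-1)>0$.

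The operator $e_-$ is injective on positive weight spaces. Apply (5) to $xe_++ye_-$. The coefficient of $y^m$ gives $\ell_k(e_-)=0$. If $m=2$, the coefficient of $xy$ then gives $\ell_k(e_+)=0$. The $K$-conjugates of $e_\pm$ span $\mathfrak p$, so $\ell_k=0$, a contradiction.

Negative indices are excluded symmetrically. Hence $u=\ell_0$. ∎

*End of the proof of Proposition 5.1.* Let $m\le2$, and let $\alpha$ be a long root of a factor of type C. We must show that $u^\alpha$ is polynomial. The factor is not a sphere, so its rank is at least two.

Choose a short root $\beta$ such that $\alpha,\beta$ are simple roots of a $C_2$ subsystem. The root vectors of $\mathfrak s_\alpha$ and $\mathfrak s_\beta$ satisfy the Serre relations. They generate a subalgebra $\mathfrak g'\cong\mathfrak{so}_5$ on which $\theta$ is the Chevalley involution. This is the symmetric pair of Lemma 5.3.

The space $\mathfrak a'=\ker\alpha\cap\ker\beta$ commutes with $\mathfrak g'$. Restrict $F$ and $u$ to $\mathfrak a'\oplus(\mathfrak g'\cap\mathfrak p)$, and project to the subspace of $V$ killed by $\mathfrak a'$.

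Expand the projection of $F$ as $\sum_Jc^JF^J(\eta)$, where the $c^J$ are monomials on $\mathfrak a'$ and $\eta\in\mathfrak g'\cap\mathfrak p$. Each $F^J$ is equivariant for the pair $(\mathfrak g',\mathfrak g'\cap\mathfrak k)$, is homogeneous of degree at most two, and satisfies (4) for that pair. Those of degree zero vanish by (4).

The projection of $u$ equals $\sum_Jc^Ju_{F^J}(\eta)$, since both maps are equivariant and they agree on $\mathfrak a$. By Lemma 5.3 it is polynomial. Restricting to $\mathfrak b_\alpha$ and projecting to $V^\alpha$ shows that $u^\alpha$ is polynomial. Lemma 5.2 completes the proof. ∎

## 6. Proofs of the theorems

### Sufficiency

For Theorem A, combine Lemma 2.1 with Propositions 3.3 and 4.1. For Theorems B and C, combine Lemma 2.1 with Proposition 5.1.

### Necessity in Theorem A

Suppose $X$ is not adjoint. A nontrivial element $\gamma\in K^+/K$ acts on $X$ as an isometry without fixed points, and it translates each maximal flat torus. So $f-\gamma^*f$ satisfies the Guillemin condition for every $f$.

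Take $f$ supported in a small ball. For $m=1$, choose $f$ non-closed. For $m=2$, let $f$ be a function times the metric. This gives an infinite-dimensional space of tensors. Only a finite-dimensional subspace of it is potential, because the conformal Killing fields of $X$ form a finite-dimensional space.

For the remaining cases we adapt the construction of [GG2, GG3]. For a homogeneous $p\in I$ and a tensor or function $w$, put
$$f(g,\xi)=\tfrac d{dt}\,w\big(g\exp(t\nabla p(\xi)),\xi\big)\big|_{t=0}.$$
Since $\nabla p(\mathfrak a)\subset\mathfrak a$, on each maximal flat this is a derivative along a parallel field. So $f$ satisfies the Guillemin condition.

Given $\lambda\in2Q$ and a homogeneous polynomial $q$ on $\mathfrak a$, choose $w$ restricting to $e^\lambda q(\xi)$ on one maximal flat torus. There
$$f=e^\lambda\,\lambda(\nabla p(\xi))\,q(\xi).$$
If $\lambda(\nabla p)\,q$ does not vanish on $\ker\lambda$, then $f$ has nonzero integral over some closed geodesic, so it is not potential. The following choices achieve this.

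* If $X$ is reducible, take roots $\alpha_1,\alpha_2$ from different components. Let $p$ be the quadratic invariant of the first component, and put $\lambda=2\alpha_1+2\alpha_2$ and $q=\alpha_1^{m-1}$.
* In type $A_r$, $r\ge2$, use coordinates with $\xi_0+\dots+\xi_r=0$. Take $p=\sum\xi_i^3$, $q=1$ and $\lambda=2(r\xi_0-\xi_1-\dots-\xi_r)$. On $\ker\lambda=\{\xi_0=0\}$, the form $\lambda(\nabla p)$ is a nonzero multiple of $\sum_{i\ge1}\xi_i^2$.

### Necessity in Theorems B and C

A zero-energy tensor on a factor pulls back to a zero-energy tensor on $X$. If the pull-back is potential, then so is the original tensor, by restriction to the factor. It therefore suffices to treat the factor itself.

On a sphere the two integral conditions coincide. So the examples above for non-adjoint spaces prove necessity in Theorem B.

Now let $X$ be of type C, with highest root $\alpha$. By the Cartan–Helgason theorem [H2, Ch. V, Thm. 4.1], there is an irreducible $V$ of highest weight $3\alpha$ with a $K$-fixed vector $v_0$, unique up to scale. The component of $v_0$ in $V_{3\alpha}$ is nonzero.

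The group $A^+$ preserves $\mathbb Cv_0$. So all weights occurring in $v_0$ lie in $3\alpha+2Q$, which is disjoint from $2Q$. For each line spanned by one of these weights, take the square of a unit linear form spanning it. The product $p$ of these squares is $W$-invariant. Hence $F=pv_0$ belongs to $E$ and satisfies (4).

Suppose $u_F$ were polynomial. Restrict to $\mathfrak b_\alpha$. Project to a seven-dimensional irreducible $\mathfrak s_\alpha$-summand, killed by $\ker\alpha$, in which $v_0$ has a component $v\ne0$. On $\mathfrak b_\alpha$ we have $p=xy\,p_1(z,xy)$, with $p_1(z,0)\ne0$ for generic $z$. For such $z$, the terms of degree two in $(x,y)$ in (1) give
$$(xe_++ye_-)(xv_++yv_-)=p_1(z,0)\,xy\,v,$$
where $v_\pm$ has $h$-weight $\pm2$. Thus $e_+v_+=e_-v_-=0$. In a seven-dimensional irreducible module this forces $v_\pm=0$, a contradiction.

So $u_F$ is not polynomial. For every $k\ge0$, the map
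$$F(\xi)\otimes\xi^{\otimes k}\in E(V\otimes\mathfrak g^{\otimes k})$$
also satisfies (4). Its rational solution $u_F\otimes\xi^{\otimes k}$ is not polynomial, because $\xi^{\otimes k}$ does not vanish on a hypersurface. By Lemma 2.1(3), there are non-potential zero-energy tensors of every order $m\ge\deg p$. ∎
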